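\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,framed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\Hist}{\mathcal{H}}
\newcommand{\slot}{\mathsf{slot}}
\newcommand{\PJ}{\mathit{PJ}}
\newcommand{\bits}{\{0,1\}}

\begin{document}

\title{Optimal Rates for Interactive Coding over Adversarial Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rate at which an alternating two-party protocol can be simulated over a binary channel in which an adversary flips an $\eps$-fraction of the bits. Haeupler [FOCS 2014] achieved rate $1-O(\sqrt{\eps\log\log(1/\eps)})$ and conjectured that this is optimal. We refute the conjecture with an efficient private-coin scheme of rate $1-O(\sqrt\eps)$. We also prove that every scheme with a fixed order of speaking has rate $1-\Omega(\sqrt\eps)$, even for random noise, and that deterministic schemes have rate $1-\Omega(\sqrt{\eps\log(1/\eps)})$ against an adversary. Both bounds are tight.

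\medskip

Our scheme shares a feature with the construction of short-circuit resilient formulas by Braverman, Efremenko, Gelles and Yitayew: the parties keep chains of accepted messages and compute the schedule of the conversation from these chains. In their setting, feedback makes the two schedules agree. Without feedback the schedules may differ, and a difference can be detected with a constant number of extra bits.
\end{abstract}

\section{Introduction}

Alice and Bob wish to hold a conversation of $n$ bits, speaking in turns, over a channel that flips an $\eps$-fraction of what they send. How much longer must the conversation become? For a single long message, an overhead of $\Theta(\eps\log(1/\eps))\cdot n$ bits is necessary and sufficient. A conversation is harder to protect, since everything said after an unnoticed error may be worthless.

Schulman~\cite{Sch92,Sch96} showed that $N=O(n)$ rounds suffice. Kol and Raz~\cite{KR13} began the study of the best possible \emph{rate} $n/N$ as $\eps\to0$. They obtained rate $1-O(\sqrt{\eps\log(1/\eps)})$ for alternating protocols under random noise.

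Haeupler~\cite{Hae14} improved this to $1-O(\sqrt\eps)$ for random or oblivious noise. Against an unrestricted adversary, who sees the inputs and the communication, he achieved
\[
1-O\Big(\sqrt{\eps\log\log(1/\eps)}\Big).
\]
He conjectured that each of the two rates is optimal in its setting. The adversarial rate has since been matched with small memory by Fathollahi, Haeupler, Resch and Wootters~\cite{FHRW24}, who restate the conjecture. To our knowledge it has not been improved, and no published lower bound on the overhead for alternating protocols exceeds the order of the bound for a single message.

We settle both conjectures for binary alternating protocols, simulated with a fixed order of speaking. The conjecture on adversarial noise is false.

\begin{theorem}[Main, informal]\label{thm:main}
Every alternating protocol can be efficiently simulated at rate $1-O(\sqrt\eps)$, with exponentially small failure probability, against a computationally unbounded adversary that flips an $\eps$-fraction of the bits. The parties share no randomness, and the adversary sees their inputs and every coin as soon as it is tossed.
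\end{theorem}

The conjecture on random noise is true, and hence Theorem~\ref{thm:main} is tight.

\begin{theorem}[Converse, informal]\label{thm:converse}
There is an alternating protocol that can only be simulated at rate $1-\Omega(\sqrt\eps)$, even if each bit is flipped independently with probability $\eps$ and the parties share randomness.
\end{theorem}

Finally, the coins in Theorem~\ref{thm:main} are necessary. The next bound matches the deterministic scheme of Cohen and Samocha~\cite{CS20}.

\begin{theorem}[Deterministic converse, informal]\label{thm:det}
A deterministic scheme that simulates the same protocol despite any $\eps$-fraction of flips has rate $1-\Omega(\sqrt{\eps\log(1/\eps)})$.
\end{theorem}

Our scheme resembles the coding scheme that Braverman, Efremenko, Gelles and Yitayew~\cite{BEGY19} designed in order to protect formulas from short-circuit faults. There, the accepted messages of each party form a chain, and the use of upcoming rounds is decided by a rule applied to the chains. Their channel has noiseless feedback, so both parties see the same chains and arrive at the same schedule without discussing it. We use chain-dependent scheduling on a channel without feedback. When the chains agree, the schedule again costs no communication. When they do not, the parties usually follow different schedules, and this is how they discover the error.

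\subsection{Technique overview}

\paragraph{Achievability: Comparing chains through the schedule.}
The parties simulate the protocol in blocks of length about $r=1/\sqrt\eps$, and check after each block whether their chains of blocks agree. An error wastes a constant number of blocks, which costs $O(\eps r)=O(\sqrt\eps)$ in rate. We can therefore afford only $O(1)$ bits per check.

Haeupler~\cite{Hae14} showed that hashes of $O(\log(1/\eps))$ bits rarely collide, even if the adversary knows the hash functions. He then compares the two hash values by a private-coin equality test. On $s$-bit strings such a test needs $\Theta(\log s)$ bits, and this is the origin of the $\log\log(1/\eps)$ term.

We never transmit the hash. Each party reads its hash as a \emph{location} in the coming block. At that location it suspends the simulation for a few rounds, sends fresh random bits, and records what it sent and heard. At the end of the block the parties compare these constant-size records. If the hashes are equal, the two pauses coincide and the simulation is unharmed. Otherwise one party pauses later than the other. Its random bits are then tossed after the other party has recorded them, so the records most likely differ. The block is garbled in this case, but it would have been discarded anyway.

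\paragraph{Converse: An error goes unnoticed.}
The hard protocol is pointer jumping on a binary tree. Haeupler's reason for his conjecture is that a scheme with overhead $\eta$ should need about $1/\eta$ rounds to notice an error, which suggests $\eta\gtrsim\eps/\eta$. To prove this we must handle schemes whose bits are arbitrary functions of the inputs.

We say that a node is \emph{announced} when its label first becomes predictable from its owner's view. An entropy inequality shows that an efficient scheme announces few nodes off the true path. It follows that the scheme mostly announces the nodes of the path in order, one per round. Its bits are also nearly uniform. Hence, after a flip, each party sees what it would see in a clean run against a different input; this kind of confusion also underlies the impossibility proof of~\cite{BEGY19}. The two parties then walk down disjoint subtrees for $\Omega(1/\eta)$ rounds, and one of them is off the path.

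Against a deterministic scheme the adversary can also choose the inputs. An isoperimetric inequality then shows that two flips can stay unnoticed until the scheme has spent logarithmically many redundant bits.

\subsection{Other related work}

Kol and Raz~\cite{KR13} prove a rate bound of $1-\Omega(\sqrt{\eps\log(1/\eps)})$ for a pointer jumping protocol that does not alternate bit by bit. Efremenko, Kol, Paramonov and Saxena~\cite{EKPS23} show, over large alphabets, that irregular orders of speaking can keep the rate bounded away from~$1$. Neither bound applies to alternating protocols. The use of pointer jumping, and of the information wasted off the path, comes from~\cite{KR13}. We also use the cut-and-paste property of protocols, as in~\cite{BJKS04}. Haeupler~\cite{Hae14} additionally considers a model in which each party decides adaptively whether to speak or listen. We make no claim about that model.

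Rate $1-O(\eps\log(1/\eps))$ is possible with noiseless feedback~\cite{GH17}, so Theorem~\ref{thm:converse} shows that feedback increases the interactive capacity of the binary symmetric channel at low noise. Under oblivious noise, the same rate is possible for protocols with long messages~\cite{HV17}.

Apart from the equality test, the ingredients of our scheme are known. Rewinding and tree codes are due to Schulman~\cite{Sch92,Sch96}. Hashing with a small-bias seed, analyzed by a union bound over noise patterns, is from~\cite{Hae14}. Codes that track a slowly moving value were introduced by Ostrovsky, Rabani and Schulman~\cite{ORS09}. Explicit asymptotically good tree codes were recently found~\cite{DO26,Wan26}, but we only need logarithmic depth. The equality test itself has two relatives. Impagliazzo and Williams~\cite{IW10} convey values by timing in a model with a common clock, whereas here every round is paid for and carries a bit. Han and Verd\'u~\cite{HV92} combine identification with the transmission of a random message, whereas here the data is worst-case and interactive.

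\subsection{Organization}
Section~\ref{sec:prelim} defines the model. Sections~\ref{sec:imp} and~\ref{sec:det} prove the two impossibility results, and Section~\ref{sec:coding} gives the coding scheme. These three sections are independent of each other. Section~\ref{sec:cap} states the consequences for interactive capacity.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations}
Logarithms are binary. We write $\Ent$ for entropy, $\Inf$ for mutual information, $h$ for the binary entropy function, and $u\sqsubseteq v$ when $u$ is a prefix of $v$. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. Throughout, $\eps>0$ is below a small absolute constant, and $n$ is even and large enough in terms of~$\eps$.

\paragraph{Interactive Protocols}
In an \emph{alternating protocol} $\pi$ of length $n$, Alice holds $x$ and sends a bit in each odd round, and Bob holds $y$ and sends a bit in each even round. Each bit is a function of the sender's input and the preceding bits. An odd round together with the next round is an \emph{exchange}.

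A \emph{scheme} for $\pi$ is a possibly randomized protocol with $N$ rounds. One bit is sent in each round, and the sender of each round is fixed in advance. The scheme \emph{fails} unless both parties output the noiseless transcript of $\pi$ on $(x,y)$. Its failure probability is the worst case over inputs, and its rate is $n/N$.

\paragraph{Noise}
There is no feedback. The channel $\mathrm{BSC}_\eps$ flips each bit independently with probability $\eps$. An \emph{$\eps$-adversary} flips at most $\eps N$ bits. It is computationally unbounded, and when it decides whether to flip a bit it knows that bit, the inputs, and all coins tossed so far.

\paragraph{Views}
In a deterministic scheme, Alice's \emph{view} after $t$ rounds is the string $\sigma\in\bits^t$ of bits she sent and received. Let $X(\sigma)$ be the set of inputs on which she sends her bits of $\sigma$ when she receives the others. Define Bob's view $\tau$ and the set $Y(\tau)$ in the same way. By induction on~$t$,
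\begin{equation}\label{eq:rect}
\text{the views are $(\sigma,\tau)$}\iff x\in X(\sigma),\ y\in Y(\tau),\text{ and the flips so far are }\sigma\oplus\tau.
\end{equation}

\paragraph{Pointer Jumping}
The nodes of the tree are the binary strings of length at most $n$. Alice owns the inner nodes of even length and Bob owns those of odd length. In the protocol $\PJ_n$, the input of a party is a one-bit label for each node it owns. Starting at the root, the owner of the current node sends its label, and both parties move to that child. The transcript is a leaf $Z\in\bits^n$.

An input \emph{agrees} with a node $v$ if all its labels on proper ancestors of $v$ point towards $v$. Thus $v\sqsubseteq Z$ if and only if both inputs agree with $v$.

\paragraph{Standard Tools}
We use the following published results.

\begin{fact}[\cite{NN93,AGHP92}]\label{fact:bias}
A seed of $O(\kappa+\log\Lambda)$ uniform bits can be expanded in polynomial time to a string $R\in\F_2^\Lambda$ such that $|\E(-1)^{\langle a,R\rangle}|\le2^{-\kappa}$ for all $a\ne0$. By Fourier expansion, the probability that $R$ lies in a given affine subspace is then within $2^{-\kappa}$ of that for a uniform string.
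\end{fact}

\begin{fact}[e.g., \cite{Spi96}]\label{fact:ecc}
A message of $s$ bits can be encoded into $O(s+T)$ bits so that any $T$ flips can be corrected, with polynomial-time encoding and decoding.
\end{fact}

\begin{fact}[\cite{Har76}]\label{fact:iso}
A set $V$ of vertices of the hypercube spans at most $\frac12|V|\log|V|$ edges.
\end{fact}

\section{Rate $1-o(\sqrt\eps)$ is Impossible}\label{sec:imp}

In this section we prove Theorem~\ref{thm:converse} in the following form.

\begin{theorem}\label{thm:bsc}
Any scheme for $\PJ_n$ over $\mathrm{BSC}_\eps$ with failure probability $\delta\le10^{-5}\sqrt\eps$ has $N\ge(1+10^{-4}\sqrt\eps)n$. This holds even with shared randomness.
\end{theorem}

Let $x,y$ be uniform, so that $Z$ is uniform. By averaging, fix all coins so that the failure probability over inputs and noise is at most $\delta$. By adding idle rounds we may assume $N\ge n$.

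Let $M_t$ be the bit sent in round $t$, and let the \emph{history} $\Hist_t=(\sigma_t,\tau_t)$ be the pair of views after round $t$. By~\eqref{eq:rect}, given $\Hist_t$ the inputs are independent and uniform on $X(\sigma_t)$ and $Y(\tau_t)$. Put
\[
\Delta=N-n+\Ent(Z\mid\Hist_N).
\]
Our goal is to show that $\Delta=\Omega(\sqrt\eps\,n)$.

\begin{lemma}\label{lem:basic}
We have $\Ent(Z\mid\Hist_N)\le1+2\delta n$ and $\Inf(x,y;\Hist_N)\le N$. Moreover, $\sum_t\big(1-\Ent(M_t\mid\Hist_{t-1})\big)\le\Delta$.
\end{lemma}
\begin{proof}
Given $\Hist_N$, let $z^*$ be Alice's most likely output. The two outputs are conditionally independent, so they coincide with probability at most the probability that Alice outputs $z^*$. Hence her output differs from $z^*$ with overall probability at most $\delta$, and $\Pr[Z\ne z^*]\le2\delta$. Fano's inequality gives the first claim.

The bit $M_t$ is determined by $x,y,\Hist_{t-1}$, and the noise in round $t$ is independent of these. So $\Inf(x,y;\Hist_N)=\sum_t\Ent(M_t\mid\Hist_{t-1})$. This sum is at most $N$, and at least $\Inf(Z;\Hist_N)=N-\Delta$.
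\end{proof}

\subsection{Announced nodes}

Let $\alpha_t(v)$ be the fraction of $X(\sigma_t)$ that agrees with $v$, and let $\beta_t(v)$ be the fraction of $Y(\tau_t)$ that does. For a node $v$ of Alice put $p_t(v)=\alpha_t(v1)/\alpha_t(v)$, and for a node of Bob put $p_t(v)=\beta_t(v1)/\beta_t(v)$. If the denominator is zero, put $p_t(v)=\frac12$. Thus $p_t(v)$ is the probability that $v$ has label~$1$, given the history and given that its owner's input agrees with it.

\begin{definition}
An inner node $v$ is \emph{announced} in round $\theta(v)=\min\{t: p_t(v)\notin(\frac14,\frac34)\}$. If there is no such round then $\theta(v)=\infty$. A node is \emph{stray} if it is announced, its owner's input agrees with it, and the other input does not. Let $W$ be the number of stray nodes.
\end{definition}

Note that $p_0(v)=\frac12$, that $\alpha_t$ changes only in Alice's rounds, and that $\beta_t$ changes only in Bob's. So a node can only be announced in a round of its owner, and the owner's view determines whether this happens.

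\begin{lemma}\label{lem:stray}
$\E W\le6\Delta$.
\end{lemma}
\begin{proof}
Let $V_A,V_B$ be the sets of nodes owned by Alice and Bob, and let $\gamma(v)=1-h(p_N(v))$. Fix a final history, and list $V_A$ by increasing depth. Whether $x$ agrees with $v$ is determined by labels that precede $v$ in the list. The chain rule for $x$ uniform in $X(\sigma_N)$ therefore gives
\[
|V_A|-\log|X(\sigma_N)|=\sum_{v\in V_A}\big(1-\Ent(x_v\mid\text{earlier labels})\big)\ge\sum_{v\in V_A}\alpha_N(v)\gamma(v).
\]
The same holds for Bob. The expected sum of the two left-hand sides is $\Inf(x,y;\Hist_N)\le N$.

Given the history, $v\sqsubseteq Z$ has probability $\alpha_N(v)\beta_N(v)$. Given also this event, the next bit of $Z$ is $1$ with probability $p_N(v)$. Hence
\begin{equation}\label{eq:chain}
n-\Ent(Z\mid\Hist_N)=\E\sum_{v\in V_A\cup V_B}\alpha_N(v)\beta_N(v)\gamma(v).
\end{equation}
Let $G_v$ be the event that the owner's input agrees with $v$ and the other input does not. For $v\in V_A$ its conditional probability is $\alpha_N(v)(1-\beta_N(v))$, and symmetrically for $v\in V_B$. Subtracting~\eqref{eq:chain} from the previous bound yields
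\[
\sum_v\E\big[\mathbf 1_{G_v}\gamma(v)\big]\le\Delta.
\]

Since the inputs are independent given $\Hist_t$, the number $p_t(v)$ is also the probability that $v$ has label $1$ given $\Hist_t$ and $G_v$. So, conditioned on $G_v$, the sequence $p_t(v)$ is a martingale. The function $1-h$ is convex and nonnegative, and $1-h(\frac14)>\frac16$. Stopping at time $\min(\theta(v),N)$ gives
\[
\E[\gamma(v)\mid G_v]\ge\tfrac16\Pr[\theta(v)<\infty\mid G_v].
\]
Multiply by $\Pr[G_v]$ and sum over $v$.
\end{proof}

For $1\le j\le n$ let $v_j$ be the prefix of $Z$ of length $j-1$, and let $\theta_j=\theta(v_j)$. If Alice owns $v_j$, call $j$ \emph{safe} when $\theta_j<\infty$ and $\beta_{\theta_j}(v_j)\ge\frac34$. If Bob owns $v_j$, use $\alpha$ in place of $\beta$.

\begin{lemma}\label{lem:safe}
The expected number of unsafe indices is at most $20\Delta$.
\end{lemma}
\begin{proof}
Let $v$ be a node of Alice. The event that $\theta(v)=t$ and $\beta_t(v)<\frac34$ is determined by $\Hist_t$. On this event,
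\[
\Pr[v\sqsubseteq Z\mid\Hist_t]=\alpha_t(v)\beta_t(v)\le3\alpha_t(v)(1-\beta_t(v))=3\Pr[v\text{ is stray}\mid\Hist_t].
\]
Bob's nodes are symmetric. Summing over $v$ and $t$, the expected number of unsafe $j$ with $\theta_j<\infty$ is at most $3\E W\le18\Delta$.

If $\theta_j=\infty$ then $h(p_N(v_j))>\frac12$. By~\eqref{eq:chain}, $\E\sum_jh(p_N(v_j))=\Ent(Z\mid\Hist_N)\le\Delta$. So these indices contribute at most $2\Delta$.
\end{proof}

\subsection{Regular windows and the cost of one flip}

Let $k=\lceil1/\sqrt\eps\rceil$. For $1\le t\le N-2k$, \emph{window $t$} consists of rounds $t,\dots,t+2k$. It is \emph{regular} if there are safe indices $j,\dots,j+2k$ with $\theta_{j+i}=t+i$ for $0\le i\le2k$. Regularity is determined by the inputs and the history up to the end of the window.

\begin{lemma}\label{lem:regular}
The expected number of irregular windows is at most $5k(41\Delta+1)$.
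\end{lemma}
\begin{proof}
Suppose that $j$ is safe and $i<j$ has the opposite parity. At time $\theta_j$, the input of the owner of $v_i$ agrees with $v_j$, and hence with $v_{i+1}$, with conditional probability at least $\frac34$. So $\theta_i\le\theta_j$. The inequality is strict because the two rounds belong to different parties.

Call $j\ge2$ \emph{ordered} if both $j-1$ and $j$ are safe. Applying the above to both indices shows that $\theta_i<\theta_j$ for all $i<j$. Let $j_1<\dots<j_g$ be the ordered indices. Their announcement rounds strictly increase. Each unsafe index excludes at most two indices from this list, so Lemma~\ref{lem:safe} gives
\[
\E[N-g]\le N-n+1+40\Delta\le41\Delta+1.
\]

Call $a<g$ a \emph{break} if $j_{a+1}>j_a+1$ or $\theta_{j_{a+1}}>\theta_{j_a}+1$. There are at most $(n-g)+(N-g)\le2(N-g)$ breaks. If $a\le g-2k$ and none of $a,\dots,a+2k-1$ is a break, then window $\theta_{j_a}$ is regular. So at least $g-2k-4k(N-g)$ of the $N-2k$ windows are regular, and at most $5k(N-g)$ are not.
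\end{proof}

Fix a window $t$ and a value $(\sigma,\tau)$ of $\Hist_{t-1}$. Condition on this history and on the absence of flips in the window. Let $P$ be the resulting distribution of the $2k+1$ bits in the window, let $D_t=2k+1-\Ent(P)$, and let $\rho_t$ be the probability that the window is irregular. Both $D_t$ and $\rho_t$ are functions of $\Hist_{t-1}$. Let $F_t$ be the event that round $t$ is flipped and the rest of the window is not.

\begin{lemma}\label{lem:flip}
Given $\Hist_{t-1}$ and $F_t$, with probability at least $\frac34-2D_t-2\rho_t$ at least $k$ stray nodes are announced during window $t$.
\end{lemma}
\begin{proof}
For $m\in\bits^{2k+1}$ let $m'$ be $m$ with its first bit flipped. Let $R_m$ be the set of pairs in $X(\sigma m)\times Y(\tau m)$ for which the window is regular when it contains no flips. Let $X_m$ and $Y_m$ be the two projections of $R_m$, and put
\[
a(m)=\frac{|X_m|}{|X(\sigma)|},\qquad b(m)=\frac{|Y_m|}{|Y(\tau)|},\qquad Q(m)=\frac{|R_m|}{|X(\sigma)||Y(\tau)|}.
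\]
Then $Q(m)\le a(m)b(m)$, $Q(m)\le P(m)$, and $\sum_mQ(m)=1-\rho_t$.

If $(x,y)\in X_m\times Y_{m'}$ and $F_t$ occurs, the views at the end of the window are $\sigma m$ and $\tau m'$, by~\eqref{eq:rect}. In particular, these rectangles are disjoint for different $m$. Pairing $m$ with $m'$ and using the inequality of arithmetic and geometric means, their total probability is
\[
\sum_ma(m)b(m')\ge\sum_m\sqrt{Q(m)Q(m')}\ge\sum_m\min\big(Q(m),Q(m')\big)\ge1-2\sum_m\big(2^{-2k-1}-Q(m)\big)_+.
\]
The last sum is at most $\rho_t$ plus the statistical distance of $P$ from uniform. By Pinsker's inequality that distance is at most $\sqrt{D_t/2}\le\frac18+D_t$. So the rectangles have total probability at least $\frac34-2D_t-2\rho_t$.

It remains to show that each $(x,y)\in X_m\times Y_{m'}$ produces $k$ stray nodes. Assume that Alice speaks in round $t$; the other case is symmetric. Choose $\tilde y$ with $(x,\tilde y)\in R_m$ and $\tilde x$ with $(\tilde x,y)\in R_{m'}$. Let $u_0,\dots,u_{2k}$ and $w_0,\dots,w_{2k}$ be the consecutive path nodes that witness regularity in these two clean runs. Alice owns the nodes with even index, and round $t+1$ is Bob's.

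By safety in round $t+1$, at least $\frac34$ of $X(\sigma m_1)$ agrees with $u_1$, and at least $\frac34$ of $X(\sigma m'_1)$ agrees with $w_1$. These two sets partition $X(\sigma)$. If $u_1\sqsubseteq w_1$, then at least $\frac34$ of $X(\sigma)$ agrees with $u_1$. But then $u_0$ was announced before round $t$, a contradiction. Likewise $w_1\not\sqsubseteq u_1$. Hence the subtrees rooted at $u_1$ and $w_1$ are disjoint.

In the run on $(x,y)$ with the flip, Alice has the input and view of the first clean run. So $u_2,u_4,\dots,u_{2k}$ are announced during the window, and $x$ agrees with them. Similarly, $w_1,w_3,\dots,w_{2k-1}$ are announced during the window, and $y$ agrees with them. The true path misses at least one of the two subtrees, and the $k$ nodes listed in that subtree are stray.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bsc}]
A window has no flips with probability $(1-\eps)^{2k+1}\ge\frac12$, independently of the inputs and the past. So Lemma~\ref{lem:regular} gives $\sum_t\E\rho_t\le10k(41\Delta+1)$.

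Let $d_s\ge0$ be one minus the entropy of $M_s$ given the realized value of $\Hist_{s-1}$. By the chain rule, $D_t$ is the expectation of $d_t+\dots+d_{t+2k}$ given $\Hist_{t-1}$ and no flips in the window. Lemma~\ref{lem:basic} then gives $\sum_t\E D_t\le2(2k+1)\Delta\le6k\Delta$.

The event $F_t$ has probability at least $\eps/2$ and is independent of $\Hist_{t-1}$. The windows for which it occurs are pairwise disjoint. By Lemmas~\ref{lem:stray} and~\ref{lem:flip},
\[
6\Delta\ge\E W\ge\frac{k\eps}2\Big(\frac34(N-2k)-832k\Delta-20k\Big)\ge\frac{k\eps n}4-416k^2\eps\Delta.
\]
Since $k\eps\ge\sqrt\eps$ and $k^2\eps\le4$, we obtain $\Delta\ge\sqrt\eps\,n/7000$. Finally, Lemma~\ref{lem:basic} gives $N-n\ge\Delta-1-2\delta n\ge10^{-4}\sqrt\eps\,n$.
\end{proof}

\section{Rate $1-O(\sqrt\eps)$ is Impossible without Randomness}\label{sec:det}

We now prove Theorem~\ref{thm:det}.

\begin{theorem}\label{thm:detformal}
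A deterministic scheme for $\PJ_n$ that is correct on all inputs and all patterns of at most $\eps N$ flips has $N\ge\big(1+\Omega(\sqrt{\eps\log(1/\eps)})\big)n$.
\end{theorem}

Fix such a scheme. Let $r=2^\ell$ be a power of two with $r=\Theta(\sqrt{\log(1/\eps)/\eps})$.

\subsection{Positions}

The \emph{deficiency} of a nonempty set $X\subseteq\bits^s$ is $K(X)=s-\log|X|\ge0$. Deleting a coordinate does not increase it. Deleting a coordinate that is constant on $X$ lowers it by one.

\begin{definition}
A \emph{$(t,b)$-position} consists of a node $f$, nonempty sets $X$ and $Y$ of labelings of Alice's and Bob's nodes in the subtree of $f$, and views $\sigma,\tau\in\bits^t$ at Hamming distance at most $b$. Each member of $X$ comes with a fixed extension to an input in $X(\sigma)$ that agrees with $f$, and likewise for $Y$ and $Y(\tau)$. The \emph{value} of the position is $|f|+K(X)+K(Y)$. Let $\Phi(t,b)$ be the least value of a $(t,b)$-position.
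\end{definition}

We use three operations on positions.
\begin{description}
\item[Restrict.] Replace $X,Y$ by nonempty subsets. Keeping a fraction $p$ of the pairs raises the value by $\log(1/p)$.
\item[Descend.] If all members of $X$ and $Y$ agree with a descendant $g$ of $f$, project both sets to the subtree of $g$. The labels on the way from $f$ to $g$ are constant, so the value does not increase. Each further constant label that is deleted lowers this bound by one.
\item[Run.] For $m,m'\in\bits^s$, keep the members whose extensions lie in $X(\sigma m)$ and $Y(\tau m')$. If both sets are nonempty we get a position at time $t+s$, where $b$ grows by the distance between $m$ and $m'$. The rectangles with $m=m'$ partition $X\times Y$.
\end{description}
Running with the most likely $m=m'$ shows that
\begin{equation}\label{eq:trivial}
\Phi(t+s,b)\le\Phi(t,b)+s.
\end{equation}
Restricting to one pair and descending to its leaf shows that $\Phi(t,b)\le n$. We also have
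\begin{equation}\label{eq:ends}
\Phi(0,0)=0\qquad\text{and}\qquad\Phi(N,b)\ge n\quad\text{for }b\le\eps N.
\end{equation}
Indeed, in an $(N,b)$-position Alice's output depends only on $x$, Bob's depends only on $y$, and both are correct. So all pairs have the same path, and the $n-|f|$ labels along it below $f$ are constant.

The next lemma says that in a nearly optimal position, almost all of the deficiency is spent on fixing one path.

\begin{lemma}\label{lem:heavy}
Let $(f,X,Y)$ be a $(t,b)$-position of value $\phi\le\Phi(t,b)+\ell$. There is a node $g\sqsupseteq f$ with $|g|\ge\phi-O(\ell)$ such that the paths of at least half of the pairs in $X\times Y$ pass through~$g$.
\end{lemma}
\begin{proof}
Walk down from $g_0=f$. At $g_i$, restrict the owner's set to the more common label of $g_i$, and move to the corresponding child $g_{i+1}$. Let $\delta_i\le\frac12$ be the fraction discarded, and let $\lambda_i=\sum_{j<i}\log\frac1{1-\delta_j}$.

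A party's \emph{slack} at $g_i$ is the deficiency of its current set minus the number of its nodes among $g_0,\dots,g_{i-1}$. The two slacks $s^A_i,s^B_i$ are nonnegative, and
\begin{equation}\label{eq:slack}
|g_i|+s_i^A+s_i^B=\phi+\lambda_i.
\end{equation}
Step $i$ lowers the owner's slack by $1-\log\frac1{1-\delta_i}\ge0$ and leaves the other slack unchanged.

Let $s_i$ be the slack of the party that does not own $g_i$. That party's set agrees with both children of $g_i$. Its projections to the two child subtrees use disjoint coordinates, so their deficiencies sum to at most $s_i$. Choose a child for which the deficiency is at most $s_i/2$. If $\delta_i>0$, we can restrict the owner's set to that child and descend. This gives a position of value at most $\phi+\lambda_i+\log(1/\delta_i)-s_i/2$. The value cannot be below $\phi-\ell$, so
\begin{equation}\label{eq:light}
\delta_i\le2^{\lambda_i+\ell-s_i/2}.
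\end{equation}

Let $g=g_{i^*}$ be the first node that is a leaf or at which some slack is below $4\ell$. We show by induction that $\lambda_i\le1$ for all $i\le i^*$. Suppose this holds up to some $i<i^*$. By~\eqref{eq:light}, $\delta_j\le2/r$ for $j\le i$, so each of these steps lowers its owner's slack by at least $\frac12$. Owners alternate, and both slacks are at least $4\ell$ at $g_i$. Hence $s_j\ge4\ell+(i-j-1)/4$. Now~\eqref{eq:light} bounds $\sum_{j\le i}\delta_j$ by a geometric series with sum $O(1/r)$, and so $\lambda_{i+1}\le1$. Thus at least half of the pairs pass through~$g$.

If $|g|>n-16\ell$ we are done, since $\phi\le n+\ell$. Otherwise assume that $s^B_{i^*}<4\ell$; the other case is symmetric. Bob owns $8\ell$ of the next $16\ell$ steps. One of them, say step $i$, must lower his slack by less than $\frac12$, which means $\delta_i>\frac14$. Since $\lambda_i\le1+16\ell$, inequality~\eqref{eq:light} gives $s_i^A=O(\ell)$. By~\eqref{eq:slack}, $|g_i|\ge\phi-O(\ell)$, and $|g|\ge|g_i|-16\ell$.
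\end{proof}

\subsection{The attack}

\begin{lemma}\label{lem:window}
Let $t+2r\le N$ and $\phi=\Phi(t,b)$. Then
\[
\Phi(t+2r,b)\le\phi+2r-\ell/4\qquad\text{or}\qquad\Phi(t+2r,b+2)\le\phi+2r-r/3.
\]
\end{lemma}
\begin{proof}
Put $D=\ell/4$ and suppose that the first inequality fails. By~\eqref{eq:trivial}, also $\Phi(t+r,b)>\phi+r-D$. Apply Lemma~\ref{lem:heavy} to an optimal $(t,b)$-position, restrict to the inputs that agree with the resulting node, and descend. We get a position $(f,X,Y)$ of value at most $\phi+1$, with $\phi-O(\ell)\le|f|\le\phi+1$.

\emph{Many clean runs.} Run $r$ rounds without flips. A transcript $m$ of probability $P(m)$ gives value at most $\phi+1+\log(1/P(m))$, so $P(m)<2^{D+1-r}$. The transcripts with $P(m)\ge2^{-r-1}$ carry at least half of the probability, so there are at least $2^{r-D-2}$ of them. Each gives value at most $\phi+r+2$, so Lemma~\ref{lem:heavy} applies and yields a node $g(m)$ of depth at least $|f|+r-O(\ell)$. Restrict to the inputs that agree with $g(m)$, without descending. We obtain disjoint rectangles $X_m\times Y_m$ of value at most $\phi+r+3$.

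Repeat this from each of these positions for $r$ more rounds. For each $m$ we obtain at least $2^{r-D-4}$ transcripts $w$, each with a rectangle $X_{mw}\times Y_{mw}\subseteq X_m\times Y_m$ of value at most $\phi+2r+5$. All paths of this rectangle pass through a node $g(mw)$ of depth at least $|f|+2r-O(\ell)$. By averaging, some $w$ occurs for a set $S\subseteq\bits^r$ of first halves with
\[
|S|\ge2^{r-2D-6}=2^r/(64\sqrt r).
\]

\emph{Two close runs with different paths.} Choose $d\le r$ with $d\ge r-O(\ell)$ such that all the nodes $g(m)$ have depth at least $|f|+d$. Partition $S$ into classes according to the ancestor of $g(m)$ at that depth. Among all labelings of the subtree of $f$, each rectangle $X_m\times Y_m$ has measure at least $2^{-r-O(\ell)}$. The labelings whose path passes through a given ancestor have measure $2^{-d}$. So each class has size $r^{O(1)}$.

For a class $C$, let $V\subseteq\bits^r$ be the set of strings within distance one of $C$. It spans at least $r|C|/2$ edges and has size $r^{O(1)}$. By Fact~\ref{fact:iso}, $|V|=\Omega(r|C|/\ell)$. If these sets were disjoint for different classes, we would have $2^r=\Omega(r|S|/\ell)$, which is false for large $r$. So there are $m,m'\in S$ in different classes at distance at most two. The paths to $g(mw)$ and $g(m'w)$ therefore fork at a node $u$ with $|u|<|f|+r$.

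\emph{Crossing the runs.} The sets $X_{mw}$ and $Y_{mw}$ each have at least $r-O(\ell)$ constant labels, and their deficiencies sum to at most $2r+O(\ell)$. So each has deficiency at most $r+O(\ell)$. The same holds for $m'w$. Hence $(f,X_{mw},Y_{m'w})$ is a $(t+2r,b+2)$-position of value at most $\phi+2r+O(\ell)$.

Suppose that Alice owns $u$. Then both sets agree with the child of $u$ that leads to $g(mw)$, and we descend to this child. This also deletes Bob's labels on the way from $u$ to $g(m'w)$. They are constant on $Y_{m'w}$, and there are at least $r/2-O(\ell)$ of them. The new value is at most $\phi+3r/2+O(\ell)\le\phi+2r-r/3$. If Bob owns $u$, descend towards $g(m'w)$ instead.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detformal}]
Start from $(t,b)=(0,0)$ and apply Lemma~\ref{lem:window} repeatedly. Stop when fewer than $2r$ rounds remain, or when the second alternative has been used $\lfloor\eps N/2\rfloor$ times. Use~\eqref{eq:trivial} for the remaining rounds. Compared with~\eqref{eq:trivial}, every application saves at least $\ell/4$, and the second alternative saves $r/3$. By~\eqref{eq:ends},
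\[
N-n\ge\min\Big(\Big\lfloor\frac N{2r}\Big\rfloor\frac\ell4,\ \Big\lfloor\frac{\eps N}2\Big\rfloor\frac r3\Big).
\]
In particular $N\ge n$, and by the choice of $r$ both terms are $\Omega(n\sqrt{\eps\log(1/\eps)})$.
\end{proof}

\section{A Coding Scheme with Rate $1-O(\sqrt\eps)$}\label{sec:coding}

In this section we prove Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:scheme}
Every alternating protocol $\pi$ of length $n$ has an alternating private-coin scheme with $N=(1+O(\sqrt\eps))n$ rounds that fails with probability at most $2^{-\eps n}$ against any $\eps$-adversary. Given black-box access to $\pi$, the parties run in time polynomial in $n$.
\end{theorem}

\subsection{The coding scheme}

Let $r$ now be the power of two with $1/\sqrt\eps\le r<2/\sqrt\eps$. Put
\[
T=\lceil2\eps n\rceil,\qquad S=100T,\qquad J=\lceil n/(2r)\rceil+2S.
\]
The scheme will have $N\le2n$ rounds, so there are at most $T$ flips. Extend $\pi$ beyond round $n$ by having both parties send zeros.

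A \emph{block} is a string of $2r$ bits, representing $r$ exchanges of $\pi$. A \emph{chain} is a sequence of blocks. Alice keeps a chain $A$ and Bob keeps a chain $B$, and $|A|,|B|$ denote their numbers of blocks. The scheme has $J$ iterations, in each of which a chain gains or loses at most one block.

\paragraph{The schedule.}
Represent a chain $A$ injectively by a vector $\langle A\rangle\in\F_2^{2rJ+1}$: write its bits, then a one, then zeros. For binary matrices $R_1,\dots,R_J$ with $\log r$ rows and $2rJ+1$ columns, let
\[
\slot_i(A)=R_i\langle A\rangle,
\]
read as an integer in $\{0,\dots,r-1\}$. The entries of all the matrices form a single string $R$, generated by Fact~\ref{fact:bias} with $\kappa=207\,T\log r$. The seed is not secret.

\paragraph{Tracking lengths.}
Each party also reports the length of its chain, using the following code.

\begin{lemma}\label{lem:track}
Let $\ell_0=0,\ell_1,\dots,\ell_J$ be nonnegative integers with $|\ell_i-\ell_{i-1}|\le1$. There is an encoder that sends a $24$-bit symbol upon learning each $\ell_i$, and a decoder that outputs an estimate $\hat\ell_i$ upon receiving that symbol, with the following guarantee. If at most $e$ symbols are corrupted, then $\hat\ell_i\ne\ell_i$ for at most $4e$ indices $i$. Both run in time polynomial in~$J$.
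\end{lemma}
\begin{proof}
Let $L=\lceil\log(J+1)\rceil$. We first find a convolutional tree code of depth $2L$. For $g_0,\dots,g_{2L-1}\in\F_8^4$, encode $a_1,a_2,\dots\in\F_8$ by $c_s=\sum_{j\le s}a_jg_{s-j}$.

If the $g_j$ are uniform and $a_1\ne0$, then $c_1,\dots,c_s$ are independent and uniform. At least half of them vanish with probability at most $2^s8^{-2s}$. Summing over the at most $8^s$ inputs and over $s$ gives $\sum_{s\ge1}4^{-s}<1$. By linearity and shift invariance, some choice of the $g_j$ therefore has the following property: if two inputs first differ at $j$, their encodings differ in more than half of the places $j,\dots,s$, for every $s\ge j$. Exhaustive search finds such a choice in time $2^{O(L)}$.

For each $q\ge0$, run a copy of this code during steps $qL+1,\dots,qL+2L$. Its $s$-th input specifies the increment $\ell_{qL+s}-\ell_{qL+s-1}$ and the $s$-th binary digit of $\ell_{qL}$, taken to be zero for $s>L$. This input has six possible values. At most two copies are active in a step, so $24$ bits suffice.

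At step $i$ the decoder takes the oldest active copy and finds, by exhaustive search, an input whose encoding is nearest to what was received. This copy either started from $\ell_0=0$ or has run for more than $L$ steps. In both cases its input determines $\ell_i$.

If the estimate is wrong, the decoded input first differs from the true one at some step $i'\le i$. Then more than a quarter of the symbols in $[i',i]$ are corrupted. Take this interval for the last wrong step, then for the last wrong step before it begins, and so on. These intervals are disjoint and cover all wrong steps, and their total length is at most $4e$.
\end{proof}

\begin{framed}
\noindent\textbf{Algorithm 1.} The coding scheme (Alice's side; Bob's iterations are symmetric).

\smallskip
\noindent\emph{Setup.} Alice samples the seed of $R$ and sends it with the code of Fact~\ref{fact:ecc}, protected against $T$ flips. Bob sends zeros meanwhile. Both chains are empty, and both length estimates are zero.

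\smallskip
\noindent\emph{For $i=1,\dots,J$:}
\begin{enumerate}
\item Compute $u=\slot_i(A)$. The next $r+6$ exchanges are used as follows.
\begin{itemize}
\item Exchanges $u+1,\dots,u+6$ are the \emph{probe}. In each of them, toss a fresh coin at the moment of sending, and send it. The $12$ bits sent and received in the probe, in order, form the \emph{tag}.
\item In the other $r$ exchanges, continue $\pi$ from the transcript $A$, ignoring the probe. The $2r$ bits sent and received form the \emph{candidate block}.
\end{itemize}
\item Send the tag and receive Bob's tag. This takes $12$ exchanges.
\item Let $\hat\ell$ be the current estimate of $|B|$.
\begin{itemize}
\item If $|A|<\hat\ell$, keep $A$ unchanged.
\item If $|A|=\hat\ell$ and the received tag equals Alice's own, append the candidate block to $A$.
\item Otherwise remove the last block of $A$, if there is one.
\end{itemize}
\item Report the new value of $|A|$ and update $\hat\ell$, using Lemma~\ref{lem:track}. This takes $24$ exchanges.
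\end{enumerate}
\noindent\emph{Output} the first $n$ bits of $A$.
\end{framed}

The senders alternate throughout. The chains only determine which exchanges a party devotes to $\pi$.

The seed has $O(T\log r+\log n)$ bits, so the number of rounds is
\[
N=O(T\log r+\log n)+2(r+42)J=n+O(n/r+rT+\log n)=(1+O(\sqrt\eps))n.
\]
This is at most $2n$, as promised. In particular, Bob always recovers the seed. All steps take polynomial time.

\subsection{Basic properties}

We classify an iteration $i$ using the chains $A,B$ at its start.

\begin{definition}
An iteration is \emph{split} if $A\ne B$. It is
\begin{itemize}
\item \emph{disturbed} if a bit is flipped during it, or if a length estimate is wrong at its start;
\item a \emph{collision} if $A\ne B$ and $\slot_i(A)=\slot_i(B)$;
\item a \emph{miss} if $\slot_i(A)\ne\slot_i(B)$ and the tags recorded by the two parties are equal.
\end{itemize}
An iteration is \emph{bad} if it is disturbed, a collision or a miss. Otherwise it is \emph{good}.
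\end{definition}

Collisions and misses are split. By Lemma~\ref{lem:track}, applied in both directions, at most $T+4T=5T$ iterations are disturbed.

Let $c$ be the number of blocks in the longest common prefix of $A$ and $B$. In $A$, each of Alice's bits is the one that $\pi$ prescribes after the preceding bits. The same holds for Bob's bits in $B$. So the common prefix is always a prefix of the correct transcript.

\begin{lemma}\label{lem:progress}
Suppose that $b$ of the first $i$ iterations are bad. Then at most $3b$ of them are split, and afterwards $c\ge i-4b$.
\end{lemma}
\begin{proof}
Let $d=|A|+|B|-2c$ be the distance between the two chains in the tree of all chains. A bad iteration raises $d$ by at most two and lowers $c$ by at most one.

Consider a good iteration. If $A=B$, the probes coincide, and the parties obtain the same tag and the same candidate block. Both append it, so $c$ grows by one and $d$ remains zero. If $|A|\ne|B|$, the longer chain loses a block and the shorter one is unchanged. If $|A|=|B|$ and $A\ne B$, the tags differ, since the iteration is neither a collision nor a miss. Both chains then lose a block.

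So a good split iteration lowers $d$ and preserves $c$. Since $d\ge0$, there are at most $2b$ such iterations. At least $i-3b$ iterations are therefore good and not split, and $c\ge(i-3b)-b$.
\end{proof}

The next lemma is the reason that a constant-size check suffices.

\begin{lemma}\label{lem:probe}
Conditioned on everything that precedes it, an iteration is a miss with probability at most $2^{-6}$.
\end{lemma}
\begin{proof}
The two slots $u_A,u_B$ are fixed by the conditioning. If they are equal there is no miss. Suppose $u_A<u_B$; the other case is symmetric.

For $1\le j\le6$, the bit that Alice records as Bob's $j$-th probe bit is the one she receives in exchange $u_A+j$. Bob tosses his $j$-th probe bit only later, in exchange $u_B+j$. Just before this toss, Alice's record is fixed, and so is the outcome of the comparisons for $1,\dots,j-1$. Whatever the adversary has done, the toss matches the record with probability $\frac12$. Equal tags require six such matches.
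\end{proof}

\subsection{Correctness: Resilience to an $\eps$-fraction of flips}

\begin{lemma}\label{lem:miss}
With probability at least $1-2^{-10T}$, fewer than $10T$ of the first $S$ split iterations are misses.
\end{lemma}
\begin{proof}
Whether an iteration is split is known at its start. So, by Lemma~\ref{lem:probe}, any $10T$ specified members of the sequence of split iterations are all misses with probability at most $64^{-10T}$. There are $\binom S{10T}\le(10e)^{10T}\le32^{10T}$ ways to specify them.
\end{proof}

\begin{lemma}\label{lem:collision}
With probability at least $1-2r^{-2T}$, fewer than $10T$ of the first $S$ split iterations are collisions.
\end{lemma}
\begin{proof}
Fix the inputs and all probe coins, which are independent of the seed. Fix also a set of at most $T$ rounds to be flipped. The iterations are now a function of $R$. Let $\mathcal B$ be the set of strings $R$ that give at least $10T$ collisions among the first $S$ split iterations.

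Suppose first that $R$ is uniform. Then $R_i$ is independent of the chains at the start of iteration $i$, so a split iteration is a collision with conditional probability $1/r$. Hence $\mathcal B$ has measure at most $(10e/r)^{10T}\le r^{-5T}$, as $r$ is large.

Next, consider an iteration that is not split and contains no flip. The two probes coincide, the tags are equal, and both candidates are the next block of the correct transcript. So the resulting chains, length reports and estimates do not depend on $R_i$. In any other iteration, they depend on $R_i$ only through the two slots, which are $2\log r$ parities of $R$.

There are at most $S+T$ such other iterations up to the $S$-th split one. Membership in $\mathcal B$ is therefore decided by a decision tree that queries at most $2(S+T)\log r$ parities. So $\mathcal B$ is a disjoint union of at most $r^{202T}$ affine subspaces. By Fact~\ref{fact:bias}, the actual string $R$ satisfies
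\[
\Pr[R\in\mathcal B]\le r^{-5T}+r^{202T}2^{-\kappa}=2r^{-5T}.
\]

The number of sets of at most $T$ rounds is at most $(2en/T)^T\le(e/\eps)^T\le r^{3T}$. So, except with probability $2r^{-2T}$ over the seed, none of these sets causes $10T$ collisions among the first $S$ split iterations. Every execution against an adaptive adversary coincides with the execution for one such set. Averaging over the probe coins completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
The conclusions of Lemmas~\ref{lem:miss} and~\ref{lem:collision} both hold except with probability $2^{-10T}+2r^{-2T}\le2^{-\eps n}$. Assume that they do.

Suppose that there are at least $S$ split iterations. By the end of the $S$-th one, at most $5T+10T+10T=25T$ iterations are bad. Lemma~\ref{lem:progress} then gives $S\le75T$, a contradiction.

So there are fewer than $S$ split iterations, and at most $25T$ bad iterations in the whole execution. By Lemma~\ref{lem:progress}, at the end $c\ge J-100T\ge n/(2r)$. Both chains therefore begin with the $n$ bits of the correct transcript.
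\end{proof}

\section{Applications to Interactive Capacity}\label{sec:cap}

For a class of schemes and a noise model, define the \emph{capacity} as the supremum of the rates at which all alternating protocols of length $n$ can be simulated, with failure probability tending to zero as $n\to\infty$.

\begin{corollary}
For binary alternating protocols and schemes with a fixed order of speaking, the following hold as $\eps\to0$.
\begin{enumerate}
\item For randomized schemes the capacity is $1-\Theta(\sqrt\eps)$, both over $\mathrm{BSC}_\eps$ and against $\eps$-adversaries, with or without shared randomness.
\item For deterministic schemes against $\eps$-adversaries the capacity is $1-\Theta(\sqrt{\eps\log(1/\eps)})$.
\end{enumerate}
\end{corollary}
\begin{proof}
By the Chernoff bound, a scheme that resists $2\eps$-adversaries also works over $\mathrm{BSC}_\eps$, up to an additional failure probability $2^{-\Omega(\eps N)}$. Likewise, a scheme that resists $\eps$-adversaries works over $\mathrm{BSC}_{\eps/2}$. Here $N\to\infty$, since a scheme for $\PJ_n$ needs $\Omega(n)$ rounds even without noise. The first item now follows from Theorems~\ref{thm:bsc} and~\ref{thm:scheme}.

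Cohen and Samocha~\cite{CS20} give a deterministic scheme of rate $1-O(\sqrt{\eps\log(1/\eps)})$ that corrects any $\eps$-fraction of flips. Together with Theorem~\ref{thm:detformal}, this proves the second item.
\end{proof}

\begin{thebibliography}{FHRW24}
\small

\bibitem[AGHP92]{AGHP92}
N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem[BEGY19]{BEGY19}
M.~Braverman, K.~Efremenko, R.~Gelles, and M.~A. Yitayew.
Optimal short-circuit resilient formulas.
In \emph{CCC}, 2019. arXiv:1807.05014.

\bibitem[BJKS04]{BJKS04}
Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar.
An information statistics approach to data stream and communication complexity.
\emph{Journal of Computer and System Sciences}, 68(4), 2004.

\bibitem[CS20]{CS20}
G.~Cohen and S.~Samocha.
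Palette-alternating tree codes.
In \emph{CCC}, 2020.

\bibitem[DO26]{DO26}
S.~Dittmer and R.~Ostrovsky.
Explicit $O(1)$ tree code.
arXiv:2611.35200, 2026.

\bibitem[EKPS23]{EKPS23}
K.~Efremenko, G.~Kol, D.~Paramonov, and R.~R. Saxena.
The rate of interactive codes is bounded away from~1.
In \emph{STOC}, 2023.

\bibitem[FHRW24]{FHRW24}
D.~Fathollahi, B.~Haeupler, N.~Resch, and M.~Wootters.
Interactive coding with small memory and improved rate.
arXiv:2408.06541, 2024.

\bibitem[GH17]{GH17}
R.~Gelles and B.~Haeupler.
Capacity of interactive communication over erasure channels and channels with feedback.
\emph{SIAM Journal on Computing}, 46(4), 2017.

\bibitem[Hae14]{Hae14}
B.~Haeupler.
Interactive channel capacity revisited.
In \emph{FOCS}, 2014.

\bibitem[Har76]{Har76}
S.~Hart.
A note on the edges of the $n$-cube.
\emph{Discrete Mathematics}, 14(2), 1976.

\bibitem[HV92]{HV92}
T.~S. Han and S.~Verd\'u.
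New results in the theory of identification via channels.
\emph{IEEE Transactions on Information Theory}, 38(1), 1992.

\bibitem[HV17]{HV17}
B.~Haeupler and A.~Velingker.
Bridging the capacity gap between interactive and one-way communication.
In \emph{SODA}, 2017.

\bibitem[IW10]{IW10}
R.~Impagliazzo and R.~Williams.
Communication complexity with synchronized clocks.
In \emph{CCC}, 2010.

\bibitem[KR13]{KR13}
G.~Kol and R.~Raz.
Interactive channel capacity.
In \emph{STOC}, 2013.

\bibitem[NN93]{NN93}
J.~Naor and M.~Naor.
Small-bias probability spaces: Efficient constructions and applications.
\emph{SIAM Journal on Computing}, 22(4), 1993.

\bibitem[ORS09]{ORS09}
R.~Ostrovsky, Y.~Rabani, and L.~J. Schulman.
Error-correcting codes for automatic control.
\emph{IEEE Transactions on Information Theory}, 55(7), 2009.

\bibitem[Sch92]{Sch92}
L.~J. Schulman.
Communication on noisy channels: A coding theorem for computation.
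In \emph{FOCS}, 1992.

\bibitem[Sch96]{Sch96}
L.~J. Schulman.
Coding for interactive communication.
\emph{IEEE Transactions on Information Theory}, 42(6), 1996.

\bibitem[Spi96]{Spi96}
D.~A. Spielman.
Linear-time encodable and decodable error-correcting codes.
\emph{IEEE Transactions on Information Theory}, 42(6), 1996.

\bibitem[Wan26]{Wan26}
H.~Wang.
Explicit asymptotically good linear tree codes with efficient decoding.
arXiv:2612.00857, 2026.

\end{thebibliography}

\end{document}
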